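\documentclass[a4paper,oneside,11pt]{article}
\usepackage{geometry,amssymb,amsmath,amsthm,mathrsfs,enumitem,hyperref}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\bphi}{\overline\phi}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\ind}{\mathbf 1}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfN}{\mathsf N}
\newcommand{\sfX}{\mathsf X}
\newcommand{\sfZ}{\mathsf Z}
\newcommand{\calS}{\mathcal S}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calR}{\mathcal R}
\newcommand{\scrC}{\mathscr C}

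\begin{document}

\title{The critical random bond FK-percolation model:\\ crossing estimates at arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider FK-percolation on $\Z^2$ with cluster weight $1<q\le4$ and i.i.d.\ random couplings. We prove that at its critical point the disorder-averaged model satisfies Russo--Seymour--Welsh estimates at every scale, uniformly in the boundary conditions, with constants that depend only on $q$. The disorder need not be weak, bounded or self-dual, and dilution is allowed. It follows that the magnetisation vanishes at the critical point and that the averaged correlations lie between two power laws. This covers the three- and four-state random bond Potts models, for which disorder is predicted to change the universality class. The main tool is a three-point connection inequality that holds for $1<q\le 4$ on every planar graph, with arbitrary edge parameters.
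\end{abstract}

\section{Introduction}

\subsection{General context}

The theory of critical planar FK-percolation with $1\le q\le4$ rests on the Russo--Seymour--Welsh (RSW) estimates of Duminil-Copin, Sidoravicius and Tassion \cite{DST}. These say that primal and dual circuits appear at every scale with probability bounded from below, whatever the boundary conditions. They imply that the phase transition is continuous and that correlations decay polynomially, and they fail for $q>4$ \cite{DGHMT}. The proof in \cite{DST} uses the parafermionic observable, and the later proof of Glazman and Lammers \cite{GL} uses the six-vertex model. Both need exactly tuned edge parameters.

What remains when the couplings are i.i.d.\ random variables? The Harris criterion \cite{Har} predicts that weak disorder is irrelevant for $q<2$, marginal for $q=2$ and relevant for $q>2$. In the last case the model is expected to remain critical, but to be governed by a different, random, fixed point \cite{Lud,CJ}. It is then no longer a perturbation of the homogeneous model at large scales. In general even its critical temperature is unknown.

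Aizenman and Wehr \cite{AW} proved that disorder makes the energy density continuous. Chayes and Shtengel \cite{CS} deduced that at a self-dual point the magnetisation vanishes and the susceptibility is infinite. Avérous and Mahfouf \cite{AM}, whose work is our starting point, proved RSW estimates for $1<q\le4$ on a torus of size $N$, for independent disorder whose strength tends to zero polynomially in $N$; see also \cite{Mah} for $q=2$. For $q=2$ and sufficiently weak symmetric two-valued disorder of fixed strength, the preprints \cite{OA1,OA2} prove quenched convergence of interfaces to SLE. For $q>4$ and weak self-dual disorder, Su and Sun \cite{SS} prove a crossing estimate at one scale, and leave open a bound at all larger scales. We know of no result in the literature that gives RSW estimates with adverse boundary conditions, or a power-law upper bound on critical correlations, for fixed disorder and $2<q\le 4$.

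In this paper we prove both, for every $1<q\le4$ and every i.i.d.\ disorder. No comparison with the homogeneous model is used.

\subsection{Setting and notations}

Let $G=(V,E)$ be a finite graph with edge parameters $p_e\in[0,1]$, and let $q\ge1$. The FK measure on configurations $\omega\subset E$ of open edges is
\[
\phi[\omega]=\frac1Z\,q^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e),
\]
where $k(\omega)$ is the number of clusters. It depends continuously on the parameters. To \emph{wire} vertices means to identify them when counting clusters. We use the following facts freely \cite{Gri}.
\begin{itemize}
\item The measure satisfies the FKG inequality. It increases stochastically when parameters are increased or vertices are wired.
\item Conditioning on the states of some edges amounts to setting their parameters to $0$ or $1$. In particular, given the union $U$ of the clusters meeting a fixed set, the rest of the configuration is FK-percolation on $G\setminus U$.
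\item Wiring two vertices together changes each probability by a factor at most $q$.
\item On a plane graph, the dual configuration is FK-percolation with parameters $p_e^\star=q(1-p_e)/(p_e+q(1-p_e))$.
\end{itemize}

A region of the plane is identified with the subgraph of $\Z^2$ that it induces, and distances are in the sup norm. Set $\Lambda_n(x)=x+[-n,n]^2$, $\Lambda_n=\Lambda_n(0)$ and $A_n=\Lambda_{2n}\setminus(-n,n)^2$. For a finite subgraph $D$, let $\phi^0_D$ and $\phi_D^1$ be the measures with free and wired boundary conditions. For $K\subset D$, let $\phi_D^K$ be the free measure in which the parameters of the edges of $K$ are replaced by $1$. Under $\phi^0_D$ and $\phi^K_D$, the edges outside $D$ are declared closed.

A \emph{random environment} is an i.i.d.\ family $\mathfrak p=(\mathbf p_e)_{e\in E(\Z^2)}$ with an arbitrary marginal law $\nu$ on $[0,1]$. We write $\P$ and $\E$ for its law and expectation. The measures above are taken with parameters $\mathfrak p$, and a bar denotes the average over the environment, as in $\bphi{}^0_D=\E\,\phi^0_D$. The probability of an increasing event is an increasing function of $\mathfrak p$. The Harris inequality for product measures therefore gives
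\begin{equation}\label{eq:harris}
\E\big[\phi[A]\,\phi'[A']\big]\ge\bphi[A]\,\bphi{}'[A']
\end{equation}
for any two such measures and any increasing events $A,A'$. In particular the averaged measures satisfy the FKG inequality. If $D_1,\dots,D_k\subset D$ are disjoint and $E_i$ is an increasing event depending on $D_i$, then
\begin{equation}\label{eq:product}
\phi^1_D[E_1\cap\dots\cap E_k]\le\prod_{i=1}^k\phi^1_{D_i}[E_i],
\end{equation}
and the factors are independent under $\P$. Finally, $\bphi{}^0_D$ and $\bphi{}^1_D$ lie between the Bernoulli percolations of parameters $\E[\mathbf p_e/(\mathbf p_e+q(1-\mathbf p_e))]$ and $\E[\mathbf p_e]$.

\begin{definition}
Let $\scrC(A_n)$ be the event that $A_n$ contains an open circuit around the origin, and $\scrC^\star(A_n)$ the same event for dual circuits. The law $\nu$ satisfies $\mathrm{RSW}(c)$ if for every $n\ge1$,
\[
\bphi{}^0_{A_n}[\scrC(A_n)]\ge c\qquad\text{and}\qquad\bphi{}^1_{A_n}[\scrC^\star(A_n)]\ge c .
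\]
\end{definition}
The boundary conditions here are the least favourable ones, so the same bounds then hold for all others.

\subsection{Main results}

Let $(J_e)$ be i.i.d.\ couplings in $[0,\infty)$ with $\P[J_e>0]>\frac12$, and set $\mathbf p_e=1-e^{-\beta J_e}$. Define
\[
\theta(\beta)=\lim_{n\to\infty}\bphi{}^1_{\Lambda_n}[0\lr\partial\Lambda_n],\qquad\beta_c=\inf\{\beta:\theta(\beta)>0\}.
\]
By comparison with Bernoulli percolation, $0<\beta_c<\infty$. Without the assumption on $\P[J_e>0]$ there is no phase transition.

\begin{theorem}\label{thm:main}
Fix $1<q\le4$. There exists $c=c(q)>0$ such that, for every law of the couplings as above, the model at $\beta=\beta_c$ satisfies $\mathrm{RSW}(c)$.
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $1<q\le4$. There exist $c,C>0$, depending only on $q$, such that the following holds at $\beta_c$.
\begin{enumerate}
\item One has $\theta(\beta_c)=0$. Almost surely, the free and wired infinite-volume measures coincide. We denote them by $\phi$.
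\item For all $n\ge2$ and $x\in\partial\Lambda_n$,
\[
n^{-C}\le\bphi[0\lr x]\le\bphi{}^1_{\Lambda_n}[0\lr\partial\Lambda_n]\le n^{-c}.
\]
\item Almost surely, $\phi^1_{\Lambda_n}[0\lr\partial\Lambda_n]\le n^{-c}$ for all large $n$.
\end{enumerate}
\end{corollary}

For $q\in\{2,3,4\}$, the quantities $\theta$ and $\phi[0\lr x]$ are, up to normalisation, the spontaneous magnetisation and the spin correlation of the random bond Potts model. The corollary thus gives a continuous transition with polynomial decay of correlations, for instance for the bond-diluted three-state Potts model.

Theorem \ref{thm:main} follows from a classification of all environments. Call $\nu$ \emph{subcritical} if $\bphi{}^1_{\Lambda_n}[0\lr\partial\Lambda_n]$ decays exponentially in $n$, and \emph{supercritical} if the law of $\mathbf p_e^\star$ is subcritical.

\begin{theorem}\label{thm:tri}
Fix $1<q\le4$. There exists $c=c(q)>0$ such that every law $\nu$ on $[0,1]$ has exactly one of the following properties: it is subcritical, it is supercritical, or it satisfies $\mathrm{RSW}(c)$. In particular every self-dual law satisfies $\mathrm{RSW}(c)$.
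\end{theorem}

\begin{remark}
Property $\mathrm{RSW}(c)$ implies that each quenched circuit probability exceeds $c/2$ with $\P$-probability at least $c/2$. In this generality that probability cannot be brought close to $1$, as the law $\nu=\frac12(\delta_0+\delta_1)$ shows. So in their own regimes \cite{AM,OA1,OA2} give quenched information that we do not recover. The condition $q\le4$ in Theorems \ref{thm:main} and \ref{thm:tri} is optimal, because constant couplings are allowed \cite{DGHMT}. We do not treat non-constant couplings with $q>4$.
\end{remark}

The assumption $q\le 4$ enters only through the following deterministic inequality.

\begin{theorem}\label{thm:three}
Fix $1<q\le4$ and set $C_q=16q^4(\sqrt q-1)^{-2}$. Let $\phi$ be an FK measure with arbitrary parameters on a finite plane graph, and let $x,y,z$ be distinct vertices of the outer face. Then
\[
\phi[x\nlr z]^2\;\phi[x\lr y\lr z]\le C_q\,\phi\big[x\nlr z,\ y\lr\{x,z\}\big].
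\]
\end{theorem}

In words, a planar graph cannot connect three boundary points in an all-or-nothing way, as it would at a first-order transition. For Bernoulli percolation, statements of this kind are due to Gladkov and Zimin \cite{GZ} and to Gladkov \cite{Gla}, who use decision trees and independence. We instead show that a certain quadratic form has at most one positive eigenvalue. The criterion that we use to add two such forms comes from the theory of log-concave and Lorentzian polynomials \cite{ALOV,BH}.

\paragraph{Strategy of the proof.} We must show that if long open paths exist with wired boundary conditions, then they exist with free ones. For the homogeneous model this step involves the renormalisation of \cite{DST,DT}, which combines primal and dual crossings. In a random environment these may be likely in different environments, so that argument does not carry over. We combine only increasing events, for which \eqref{eq:harris} is available.

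In Section \ref{sec:three} we prove Theorem \ref{thm:three}, and deduce that a wired boundary can be replaced by an arbitrarily small wired seed. In Section \ref{sec:clusters} we bound the number of crossing clusters. This shows that open paths are regular enough to be glued into circuits. In Section \ref{sec:seeds} we show that a seed can then reproduce itself along any route, and that two seeds which reproduce each other along the two halves of a ring can both be removed. Section \ref{sec:proofs} concludes. Sections \ref{sec:clusters} and \ref{sec:seeds} are valid for every $q\ge1$.

\section{A connection inequality on planar graphs}\label{sec:three}

In this section the parameters are deterministic. We write $\sqrt q=1+s$, so that $0<s\le1$.

\subsection{A covariance inequality for loop networks}

A \emph{network} is a finite directed graph whose edges are called \emph{strands}. Each of its vertices is a \emph{source} (one outgoing strand), a \emph{sink} (one incoming strand) or a \emph{node} (two incoming and two outgoing strands). A node has two states, which are the two ways of matching its incoming and outgoing strands. The two states carry non-negative weights, not both zero.

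A choice of states splits the strands into closed loops and into paths $\gamma_1,\gamma_2,\dots$, one from each source. Its weight $w$ is the product of the weights of the states, times $(1+s)$ to the power of the number of closed loops. Normalising $w$ gives a probability measure $\mathbb P$. For a real function $f$ on strands, set
\[
X(f)=\sum_{a\in\gamma_1}f(a),\qquad Y(f)=\sum_{a\in\gamma_2}f(a).
\]

\begin{lemma}\label{lem:cov}
For every network with at least two sources and every $f$,
\[
2s\,\mathrm{Cov}\big(X(f),Y(f)\big)\le(1-s)\,\mathrm{Var}\big(Y(f)\big).
\]
\end{lemma}

\begin{proof}
Define a symmetric bilinear form by $H(f,g)=\sum w\cdot h(f,g)$, where the sum is over all choices of states and
\[
h(f,g)=s\big(X(f)Y(g)+X(g)Y(f)\big)-(1-s)\,Y(f)Y(g).
\]
Call a form \emph{hyperbolic} if it has at most one positive eigenvalue, or equivalently if it is non-positive on some hyperplane.

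\paragraph{Step 0: A fact of linear algebra.} Let $H$ be hyperbolic, with $H(g,g)\ge0$ and $H(g,\cdot)\ne0$. Then $H$ is non-positive on the kernel of $H(g,\cdot)$.

Indeed, suppose that $H(f,f)>0$ and $H(g,f)=0$. Then $H$ is non-positive on the $H$-orthogonal complement $f^\perp$, which contains $g$. Hence $H(g,g)=0$, and by Cauchy--Schwarz $H(g,\cdot)$ vanishes on $f^\perp$. It also vanishes at $f$, which is a contradiction.

\paragraph{Step 1: The form $H$ is hyperbolic.} Call a node \emph{random} if both its weights are positive. We argue by induction on the number of random nodes. Follow $\gamma_1$ from its source until it meets a random node or a sink.

If it meets a sink, then $X$ is a deterministic linear form. On its kernel, $h(f,f)=-(1-s)Y(f)^2\le0$, so $H$ is hyperbolic. This is where $q\le4$ is used.

Otherwise $\gamma_1$ enters a random node $v$ through a strand $a$, which belongs to $\gamma_1$ in every configuration. Let $b$ be the other strand entering $v$, and set
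\[
g=\ind_a+s\,\ind_b .
\]
Write $H=w_0H_0+w_1H_1$, where $w_0,w_1$ are the weights at $v$ and $H_i$ is the form obtained by freezing $v$ in state $i$ with weight $1$. Both $H_i$ are hyperbolic by induction. We claim that $H_0(g,\cdot)=H_1(g,\cdot)$. Fix the states of all other nodes and follow $b$ backwards. There are three cases.
\begin{itemize}
\item \emph{One reaches the source of $\gamma_2$.} In both states $X(g)=1$ and $Y(g)=s$, so that
\[
h(g,f)=sY(f)+s^2X(f)-s(1-s)Y(f)=s^2\big(X(f)+Y(f)\big).
\]
Switching $v$ exchanges the final parts of $\gamma_1$ and $\gamma_2$. It changes neither $X(f)+Y(f)$ nor the loops.
\item \emph{One reaches the source of a third path.} In both states $X(g)=1$, $Y(g)=0$ and $h(g,f)=sY(f)$. Switching $v$ changes neither $\gamma_2$ nor the loops.
\item \emph{One returns to $v$.} Then $\gamma_2$ does not depend on the state of $v$, and $Y(g)=0$. In one state $b\in\gamma_1$ and $h(g,f)=s(1+s)Y(f)$. In the other $h(g,f)=sY(f)$, but $b$ lies on an additional loop, which has weight $1+s$.
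\end{itemize}
This proves the claim. In all cases $h(g,g)\ge0$, and $h(g,f)>0$ when $f$ is the indicator of the first strand of $\gamma_2$. By Step 0, the forms $H_0$ and $H_1$ are non-positive on the same hyperplane. Hence so is $H$.

\paragraph{Step 2: Conclusion.} Let now $g$ be the indicator of the first strand of $\gamma_1$. Then $H(g,g)=0$, and $H(g,f)$ is a positive multiple of $\mathbb E[Y(f)]$. Changing $f$ on the first strand of $\gamma_2$ adds a constant to $Y(f)$, so we may assume that $\mathbb E[Y(f)]=0$. Step 0 then gives $H(f,f)\le0$, which is the statement.
\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}

The left-hand side vanishes unless $x,y,z$ lie in the same component of the graph, so assume that the graph is connected. Consider its loop representation \cite[Section 6.1]{Gri}. The nodes are the edges of the graph. The strands are the corners, that is, the medial edges, oriented with the primal vertex on their left. The two states of a node correspond to the edge being open or closed. By Euler's formula a configuration $\omega$ has $2k(\omega)+|\omega|-|V|$ loops. Hence $\phi$ is the network measure with weights $p_e/\sqrt q$ and $1-p_e$.

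At each of $x,y,z$, choose a corner in the outer face and cut it in two, creating a sink and a source. The loop through this corner was the outer boundary of the cluster of the vertex. Cutting therefore destroys one, two or three loops, and the new network measure $\mathbb P$ satisfies $q^{-1}\phi\le\mathbb P\le q\phi$.

The path starting at one of the three vertices ends at the next one, in cyclic order, that lies in the same cluster. As the statement is symmetric in $x$ and $z$, we may take this order to be $x\to y\to z\to x$. Let $\gamma_1$ start at $z$ and $\gamma_2$ start at $y$. Given $t\in[0,1]$, let $f$ equal $1$ on the strand ending at the sink $x$, $t$ on the strand ending at the sink $z$, and $0$ elsewhere. Set
\[
\alpha=\mathbb P[x\lr y\lr z],\qquad\delta=\mathbb P[x\nlr z],\qquad\eta=\mathbb P[x\nlr z,\ y\lr\{x,z\}].
\]
The variables $X=X(f)$ and $Y=Y(f)$ take values in $[0,1]$. Outside the event of probability $\eta$ they are equal to
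\[
X_0=t+(1-t)\ind_{x\lr z},\qquad Y_0=t\,\ind_{x\lr y\lr z},
\]
and on that event $Y_0=0$. Therefore
\[
\mathrm{Cov}(X,Y)\ge\mathrm{Cov}(X_0,Y_0)-2\eta=t(1-t)\alpha\delta-2\eta,\qquad\mathrm{Var}(Y)\le t^2\alpha+\eta .
\]
Lemma \ref{lem:cov} gives $2st(1-t)\alpha\delta\le t^2\alpha+4\eta$. Taking $t=s\delta/2$ yields $s^2\delta^2\alpha\le16\eta$. Returning from $\mathbb P$ to $\phi$ costs a factor $q^4$. \qed

\subsection{Shortening a wired arc}

Theorem \ref{thm:three} is linear in the probabilities involving $y$. It can therefore be summed along an exploration.

\begin{lemma}\label{lem:set}
In Theorem \ref{thm:three}, the vertex $y$ may be replaced by any connected set of vertices $F$ that meets the outer face and contains neither $x$ nor $z$:
\[
\phi[x\nlr z]^2\,\phi[x\lr z,\ x\lr F]\le C_q\,\phi\big[x\nlr z,\ F\lr\{x,z\}\big].
\]
\end{lemma}

\begin{proof}
List $F$ as $y_1,y_2,\dots$, where $y_1$ is on the outer face and every other $y_i$ has an earlier neighbour. Let $\tau$ be the first $i$ such that $y_i\lr\{x,z\}$. On the event $\tau\ge i$, condition on the union $U$ of the clusters of $y_1,\dots,y_{i-1}$. If $y_i\in U$ then $\tau\neq i$. Otherwise $x,y_i,z$ lie on the outer face of $G\setminus U$, and the conditional probability of $x\nlr z$ is at least $\phi[x\nlr z]$. Applying Theorem \ref{thm:three} to $G\setminus U$ and averaging over $U$ gives
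\[
\phi[x\nlr z]^2\,\phi[\tau=i,\ x\lr z]\le C_q\,\phi[\tau=i,\ x\nlr z].
\]
It remains to sum over $i$.
\end{proof}

\begin{proposition}\label{prop:halve}
Let $D$ be an axis-parallel lattice rectangle and $I$ an arc of $\partial D$. Let $F\subset D\setminus I$ be a connected set meeting $\partial D$. If a vertex divides $I$ into two arcs $I_1$ and $I_2$, then for all edge parameters,
\[
\phi_D^{I}[I\lr F]\le8C_q\Big(\phi_D^{I_1}[I_1\lr F]+\phi_D^{I_2}[I_2\lr F]\Big).
\]
\end{proposition}

\begin{proof}
Let $x\in I_1$ and $x'\in I_2$ be the endpoints of $I$. Attach a new vertex $z$ to $x'$ by an edge drawn outside $D$. Start from $\phi^{I_1}_D$, with parameter $0$ on the new edge. Raise this parameter continuously to $1$. Then raise the parameters of the edges of $I_2$ to $1$, one at a time, starting from $x'$. The probability of $x\lr z$ moves continuously from $0$ to $1$. Let $\psi$ be the measure at a moment when it equals $\frac12$.

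On the event $x\nlr z$, every edge whose parameter has been raised touches the cluster of $z$. Conditioning on this cluster gives $\psi[x\nlr z,\,x\lr F]\le\phi_D^{I_1}[I_1\lr F]$. In the same way, conditioning on the cluster of $x$, which contains $I_1$, gives $\psi[x\nlr z,\,z\lr F]\le\phi_D^{I_2}[I_2\lr F]$. By Lemma \ref{lem:set}, it is now enough to show that
\[
\psi[x\lr F\mid x\lr z]\ge\phi_D^I[I\lr F].
\]
On the event $x\lr z$, condition on the open path $\Gamma$ from $x$ to $x'$ that is closest to $I$, and on the edges between $\Gamma$ and $I$. If $\Gamma$ meets $F$, then $x\lr F$. Otherwise $F$ lies on the unexplored side of $\Gamma$, because it is connected and meets $\partial D\setminus I$. On that side the conditional law has the original parameters and is wired along $\Gamma$, so it dominates the restriction of $\phi^I_D$. Every path from $I$ to $F$ contains a path from $\Gamma$ to $F$ on that side, and the inequality follows.
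\end{proof}

\section{Counting crossing clusters in a random environment}\label{sec:clusters}

\subsection{Statement of the result and setup of the proof}

Let $\psi$ be an FK measure on a finite subgraph of $\Z^2$, possibly with wired vertices and possibly depending on $\mathfrak p$. Missing edges are given the parameter $0$. We say that $\psi$ is \emph{below} (respectively \emph{above}) the environment on a region if no interior vertex of the region is wired and the parameters there are at most (respectively at least) those of $\mathfrak p$.

Let $r$ be a power of $2$ and $x\in r\Z^2$. An \emph{$r$-cell at $x$} is a cluster of $\omega\cap\Lambda_{2r}(x)$ that meets both $\Lambda_r(x)$ and $\partial\Lambda_{2r}(x)$. Let $\sfZ_r(x)$ be the number of these cells, and set $\sfZ_r(U)=\sum_{x\in U\cap r\Z^2}\sfZ_r(x)$.

\begin{proposition}\label{prop:cells}
There exists $M=M(q)$ such that $\E\,\psi[\sfZ_r(x)]\le M$ for every law $\nu$, every power of two $r\ge8$, and every $\psi$ that is both above and below the environment on $\Lambda_{2r}(x)$.
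\end{proposition}

In this section and the next, a \emph{rectangle} has sides parallel to the axes or to the diagonals, and two opposite sides are called its \emph{ends}. It is \emph{long} if its ends are strictly shorter than its other sides. We write $R^\perp$ for the rectangle $R$ with the other choice of ends. If $R$ has its corners in $\Z^2$, a \emph{crossing} is an open path in $R$ joining the ends, and $\sfX(R)$ is the number of clusters of $\omega\cap R$ that contain a crossing.

Cell counts are useful because of the following deterministic lemma, proved in Appendix \ref{app}. It is in the spirit of Aizenman and Burchard \cite{AB}.

\begin{lemma}\label{lem:geo}
Let $U\subset\mathbb R^2$ be open and bounded, $U'\subset U$ compact and $d>0$. Let $(a_j)_{j\in\calJ}$ be positive integers, indexed by an infinite set $\calJ\subset\mathbb N$. There exist $j_0$ and a finite family $\calR$ of long rectangles in $U$, with dyadic corners and diameter at most $d/10$, such that the following holds whenever $n$ is a large power of $2$. If $\omega$ contains a path in $nU'$ of diameter at least $dn$, and
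\[
\sfZ_{2^{-j}n}(nU)\le a_j\qquad\text{for all }j\in\calJ\text{ with }j\le j_0,
\]
then $\omega$ contains a crossing of $nR$ for some $R\in\calR$.
\end{lemma}

\subsection{Channels}

Let $R$ be a rectangle and $\Omega\subset R$ a set of vertices. Consider FK-percolation with parameters $\mathfrak p$ on the graph induced by $\Omega$, with all the vertices lying on the ends of $R$ wired together. Let $\sfb(\Omega)$ be the probability that it contains a crossing. This quantity increases with $\Omega$ and with $\mathfrak p$.

We call $\Omega$ a \emph{channel} if $\sfb(\Omega)>\frac12$, and write $\sfN(R)$ for the maximal number of disjoint channels. Given such a maximal family, the \emph{channel measure} of $R$ is obtained by wiring the ends together and giving the parameter $0$ to every edge that is not inside a channel. Under this measure the channels are independent, so
\begin{equation}\label{eq:bN}
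1-\sfb(R)\le2^{-\sfN(R)} .
\end{equation}

Whether $\Omega$ is a channel depends only on the environment in $\Omega$. The van den Berg--Kesten--Reimer inequality \cite{BK,Rei} states that, for a product measure on a finite space, two events occur disjointly with probability at most the product of their probabilities. It gives
\[
\P[\sfN(R)\ge i+j]\le\P[\sfN(R)\ge i]\,\P[\sfN(R)\ge j]
\]
for finitely supported $\nu$. The general case follows by rounding the parameters down and passing to the limit. Summing over multiples of $i$, we obtain
\begin{equation}\label{eq:BK}
\P[\sfN(R)<i]\cdot\E[\sfN(R)]\le i\qquad\text{for all }i\ge1 .
\end{equation}

The next lemma compares crossing clusters with channels. Its first and last bounds are standard exploration arguments, as in \cite{DT}.

\begin{lemma}\label{lem:channels}
If $\psi$ is below the environment on $R$, then
\begin{equation}\label{eq:X}
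\psi[\sfX(R)\ge3]\le\sfb(R)\qquad\text{and}\qquad\psi[\sfX(R)]\le16\,\sfN(R)+8.
\end{equation}
If $\psi$ is above the environment on $R$, then for every increasing event $A$,
\begin{equation}\label{eq:bridge}
\psi\big[A\cap\{\sfX(R)\le1\}\big]\ge q^{-1}\,\sfb(R^\perp)\,\psi[A].
\end{equation}
\end{lemma}

\begin{proof}
Think of the ends as the left and right sides, and write $\sfX=\sfX(R)$, $\sfN=\sfN(R)$. The \emph{gap} between two crossing clusters is the union of those components of their complement in $R$ that lie between them and meet both ends. A gap $\Omega$ is attached to the rest of the graph only by closed edges and by vertices on the ends. So, given all the edges not inside $\Omega$, it contains a crossing with probability at most $\sfb(\Omega)$. Applying this to the lowest and highest crossing clusters gives the first bound.

For the second bound let $k=4\sfN+2$. Condition on the event that $k$ prescribed subgraphs are crossing clusters. At most $\sfN$ of the $k-1$ gaps between consecutive ones are channels. The expected number of these gaps that contain a crossing is thus at most $\sfN+\frac{k-1}2\le\frac34(k-1)$. Now sum over all choices of the subgraphs. Among the $k$-subsets of $\{1,\dots,\sfX\}$, exactly $\binom{\sfX-1}k$ have a non-empty $i$-th gap, where binomial coefficients with negative top entry are zero. Hence $\psi[\binom{\sfX-1}k]\le\frac34\psi[\binom\sfX k]$. With $W=\binom{\sfX-1}{k-1}$, this reads $\psi[\sfX W]\le4k\,\psi[W]$. Since $W$ is a non-decreasing function of $\sfX$, we have $\psi[\sfX W]\ge\psi[\sfX]\psi[W]$. So $\psi[\sfX]\le4k$, which is also true when $\psi[W]=0$.

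For \eqref{eq:bridge}, on the event $\sfX\ge1$ condition on the lowest and highest crossings and on all edges not strictly between them. The conditional law is an FK measure in which each of the two crossings is wired. By monotonicity, and after wiring them together at the cost of a factor $q$, they are connected in $R$ with probability at least $q^{-1}\sfb(R^\perp)$. This event implies $\sfX=1$, and it is positively correlated with $A$ under the conditional law.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cells}}

Let $S_r=[0,r]\times[0,3r]$, with its two longer sides as ends, and set $m(r)=1+\E[\sfN(S_r)]$. A star denotes the same objects for the dual model, and $\mu(r)=\min(m(r),m^\star(r))$.

\paragraph{Step 0: Reduction to a bound on $\mu$.} A path from $\Lambda_r(x)$ to $\partial\Lambda_{2r}(x)$ crosses one of a bounded number of copies of $S_{r/8}$ placed well inside the annulus between the two boxes. Distinct cells give distinct crossing clusters. By \eqref{eq:X},
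\begin{equation}\label{eq:Zm}
\E\,\psi[\sfZ_r(x)]\le C\,m(r/8)\qquad\text{if $\psi$ is below the environment on }\Lambda_{2r}(x).
\end{equation}
If there are $k\ge2$ cells at $x$, then the annulus is crossed by $k$ dual paths, no two of which are dual-connected inside it. Hence $\E\,\psi[\sfZ_r(x)]\le C\,m^\star(r/8)$ if $\psi$ is above the environment. It suffices to show that $\mu(r)$ is bounded, uniformly over laws and powers of two.

Suppose that it is not. For each $k$, choose a law and let $n=n_k$ be the first power of two with $\mu(n)>k$. Since $\sfN(S_n)\le3n+1$, we have $n\to\infty$. For each $j\ge4$, at least one of $m(2^{-j-3}n)$ and $m^\star(2^{-j-3}n)$ is at most $\mu(n)$. After passing to a diagonal subsequence and, if needed, exchanging the primal and dual models, we get an infinite set $\calJ\subset\{4,5,\dots\}$ such that
\begin{equation}\label{eq:record}
m(2^{-j-3}n)\le m(n)\qquad\text{for every $j\in\calJ$ and all large }k.
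\end{equation}

\paragraph{Step 1: Many channels cross a long rectangle.} Let $\psi$ be the channel measure of $S_n$. Set $U=(\frac14,\frac34)\times(-1,4)$, $U'=[\frac38,\frac58]\times[0,3]$ and $d=\frac14$. By \eqref{eq:Zm} and \eqref{eq:record}, there is an absolute integer $C_1$ such that
\[
\E\,\psi[\sfZ_{2^{-j}n}(nU)]\le C_14^j\,m(n)\qquad\text{for }j\in\calJ\text{ and large }k.
\]
Take $j_0$ and $\calR$ from Lemma \ref{lem:geo} with $a_j=C_18^j$, and apply that lemma to the configuration in each channel separately. Every cell belongs to one channel. So the expected number of channels that violate one of the cell bounds is at most $\sum_{j\ge4}2^{-j}m(n)=m(n)/8$. The expected number of crossed channels is at least $(m(n)-1)/2$. For large $k$ we deduce that
\[
\sum_{R\in\calR}\E\,\psi[\sfX(nR)]\ge m(n)/4 .
\]
By \eqref{eq:X}, along a subsequence there is $R\in\calR$ with $\E[\sfN(nR)]\to\infty$. Then \eqref{eq:BK} and \eqref{eq:bN} show that $\sfb(nR)\to1$ in $\P$-probability.

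\paragraph{Step 2: There are few dual channels.} Let $w<\ell$ be the Euclidean side lengths of $R$, and choose $w<w'<\ell'<\ell$. Let $R'$ be a rectangle of the dual lattice that is, up to rounding, concentric with and parallel to $nR$, has side lengths $w'n$ and $\ell'n$, and has its longer sides as ends.

Seen from the primal lattice, the measure defining $\sfb^\star(R')$ has all edges open beyond the two shorter sides of $R'$. Its parameters on $nR$ are therefore at least $\mathfrak p$, and each end of $nR$ is wired. A crossing of $nR$ excludes a dual crossing of $R'$, so
\[
\sfb^\star(R')\le q\,\big(1-\sfb(nR)\big).
\]
Thus $\P[\sfN^\star(R')=0]\to1$, and \eqref{eq:BK} gives $\E[\sfN^\star(R')]\le2$ for large $k$. The same bound holds for the images of $R'$ under translations and quarter turns.

Consider a dual crossing of $S_n^\star$. Follow it from a point midway between the ends, until one side of its bounding box (taken parallel to $R$) reaches the length $(w'+\ell')n/2$. This subpath crosses an image of $R'$, with a margin of order $n$ in both directions. Consequently there is a deterministic family of images of $R'$, of bounded cardinality and away from the ends of $S^\star_n$, one of which is crossed by each dual crossing of $S_n^\star$. Apply \eqref{eq:X} to these images under the channel measure of $S^\star_n$. The expected number of crossed dual channels is bounded, and it is at least $(m^\star(n)-1)/2$. This contradicts $m^\star(n)>k$. \qed

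\section{From small wired seeds to circuits}\label{sec:seeds}

\subsection{Statement of the result and setup of the proof}

To avoid tracking constants, we fix a sequence of laws $\nu_k$ and a sequence $n=n_k\to\infty$ of powers of $2$. Limits in $k$ are taken along a fixed free ultrafilter, so that they always exist. A sequence of probabilities is \emph{negligible} if its limit is $0$. If a finite union of events is non-negligible, then so is one of the events.

Lengths and coordinates are now dyadic rationals, independent of $k$ and measured in units of $n$. In particular $B_r(x)=\Lambda_{rn}(nx)$ and $B_r=B_r(0)$. For a union of faces $K$, let $\calS(K)$ be the event that no face of $K$ is joined to infinity by a dual-open path. This event is increasing. For a box $K$, it means that an open circuit surrounds the interior of $K$.

\begin{definition}\label{def:spread}
We say that \emph{seeds spread} if there exist $0<a<L$ such that $\bphi{}^{B_\rho}_{B_L}[B_\rho\lr\partial B_a]$ is non-negligible for every $0<\rho<a$.
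\end{definition}

\begin{proposition}\label{prop:seeds}
If seeds spread, then $\bphi{}^0_{B_L}[\calS(B_a)]$ is non-negligible for some $0<a<L$.
\end{proposition}

\subsection{Gluing arms into a circuit}

Write $K^{+t}$ for the $t$-neighbourhood of a set $K$.

\begin{lemma}\label{lem:glue}
Let $D$ be a box, and let $K\subset D$ be a box or the empty set. Assume that $B_{300d}(z)\subset D\setminus K$ and that $\bphi{}^K_D[B_d(z)\lr\partial B_{2d}(z)]$ is non-negligible. Then $\bphi{}^{K^{+200d}}_{D^{+200d}}[\calS(B_d(z))]$ is non-negligible.
\end{lemma}

\begin{proof}
Set $\mu_t=\bphi{}^{K^{+t}}_{D^{+t}}$. By monotonicity and the translation invariance of $\P$, every increasing event $A$ satisfies
\begin{equation}\label{eq:shift}
\mu_{t+\|u\|}[A+u]\ge\mu_t[A],
\end{equation}
where $A+u$ is the translated event. Moreover $\mu_t[A]$ increases with $t$.

\paragraph{Step 1: A long rectangle is crossed.} Let $U$ be the interior of $B_{3d}(z)$ and $U'=B_{2d}(z)$. By Proposition \ref{prop:cells}, for each large $j$ the $\mu_0$-expected number of $2^{-j}n$-cells at points of $U$ is bounded in $k$. By Markov's inequality we can choose the $a_j$ so that the cell bounds of Lemma \ref{lem:geo} fail with arbitrarily small probability. Hence some long rectangle $R\subset B_{3d}(z)$, of diameter at most $d/10$, is crossed with non-negligible $\mu_0$-probability.

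Let $Q\subset B_{4d}(z)$ be a square concentric with and parallel to $R$, whose side length lies strictly between those of $R$. Choose $0<\kappa<d/10$ such that every crossing of $R+u$ with $\|u\|\le2\kappa$ contains a crossing of $Q$.

\paragraph{Step 2: Extending the crossing.} Let $v=(\kappa,0)$, and let $\Sigma$ be the horizontal strip of width $8d$ centred at $z$. Let $F_j$ be the event that one cluster of $\omega\cap\Sigma$ contains crossings of both $R$ and $R+jv$. By Step 1, $\mu_0[F_0]$ is non-negligible. Assume that $\mu_{4\kappa j}[F_j]$ is non-negligible and that $j\kappa<26d$. We show that the same holds for $j+1$ or for $j+2$.

Let $t=4\kappa j+2\kappa$ and $Q'=Q+jv$. Note that $Q'\subset D\setminus K^{+t}$. By \eqref{eq:shift} and the FKG inequality, the event
\[
A=F_j\cap(F_j+v)\cap(F_j+2v)
\]
is non-negligible under $\mu_t$. We claim that $A\cap\{\sfX(Q')\le2\}$ is non-negligible as well. If $\E[\sfb(Q')]$ is negligible, this follows from the first bound in \eqref{eq:X}. Otherwise $\E[\sfb(Q'^\perp)]=\E[\sfb(Q')]$ is non-negligible, since $Q'$ is a square, and the claim follows from \eqref{eq:bridge} and \eqref{eq:harris}.

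On $A$, each of the three clusters witnessing the events $F_j+iv$ crosses $Q'$. If $\sfX(Q')\le2$, two of them coincide, say for $i<i'$. Then $F_{j+i'-i}+iv$ occurs. One of these three events is therefore non-negligible under $\mu_t$, and \eqref{eq:shift} translates it back.

\paragraph{Step 3: Closing the circuit.} We obtain $j$ with $26d\le j\kappa\le27d$ such that $\mu_{108d}[F_j]$ is non-negligible. The event $F_j$ implies a horizontal crossing of $z+[3d,23d]\times[-4d,4d]$. The same argument applies in the vertical direction. By \eqref{eq:shift} and the FKG inequality, under $\mu_{200d}$ the four rectangles forming $B_{10d}(z)\setminus B_{2d}(z)$ are all crossed lengthwise with non-negligible probability. This implies $\calS(B_d(z))$.
\end{proof}

\subsection{Moving a seed}

Let $D$ be a simply connected region. We write $K\rightsquigarrow K'$ \emph{in} $D$ if $\bphi{}^K_D[\calS(K')]$ is non-negligible. This relation is preserved by lattice symmetries, by enlarging $K$ or $D$, and by shrinking $K'$. By the FKG inequality, $K\rightsquigarrow K'$ and $K\rightsquigarrow K''$ imply $K\rightsquigarrow K'\cup K''$.

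The relation is also transitive when the middle set $K'$ is a box. By \eqref{eq:harris}, this follows from
\begin{equation}\label{eq:trans}
\phi^K_D[\calS(K'')]\ge\phi^K_D[\calS(K')]\;\phi_D^{K'}[\calS(K'')].
\end{equation}
To prove \eqref{eq:trans}, on $\calS(K')$ let $H$ be the union of the faces that are dual-connected to $K'$, with its holes filled in. The value of $H$ is determined by the edges that it contains, and its boundary is an open circuit. Opening all edges of $H$ changes neither the conditional law outside $H$ nor the occurrence of $\calS(K'')$. So the conditional probability of $\calS(K'')$ is $\phi_D^{K\cup H}[\calS(K'')]\ge\phi^{K'}_D[\calS(K'')]$.

\begin{lemma}\label{lem:move}
Assume that seeds spread. There exist $a>0$ and a multiple $W\ge 10a$ of $a$ with the following properties.
\begin{enumerate}
\item For every path in $a\Z^2$ from $x$ to $y$, one has $B_{3a}(x)\rightsquigarrow B_{3a}(y)$ in any simply connected region that contains the $W$-neighbourhood of the path.
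\item For every $L'>2a$, the probability $\bphi{}^1_{B_{L'}}[B_a\lr\partial B_{2a}]$ is non-negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $a$ and $L$ from Definition \ref{def:spread}. We may assume that $L\ge2a$ is a multiple of $a$. Set $d=2^{-12}a$ and $W=2L+6a$. For some $z\in d\Z^2$ with $\|z\|=a$, the probability $\bphi{}^{B_d}_{B_L}[B_d(z)\lr\partial B_{2d}(z)]$ is non-negligible. Lemma \ref{lem:glue} gives $B_{a/4}\rightsquigarrow B_d(z)$ in $B_{2L}$. Taking unions of translates, we get for $x\in d\Z^2$ and $r\in d\mathbb N$ that
\[
B_{r+a/4}(x)\rightsquigarrow B_r(x+z)\quad\text{in }B_{r+2L}(x).
\]
The same holds for every image of $z$ under the symmetries of the square. Among these images are $(a,h)$, $(a,-h)$, $(h,a)$ and $(-h,a)$ for some $h$. Using them in succession gives $B_{3a}\rightsquigarrow B_{2a}\big((2a,2a)\big)$ in $B_W$. The four rotations of the last box cover $B_{4a}$, so
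\[
B_{3a}\rightsquigarrow B_{4a}\quad\text{in }B_W .
\]
The box $B_{4a}$ contains $B_{3a}(y)$ for every neighbour $y$ of $0$ in $a\Z^2$. The first item follows by transitivity.

For the second item, apply the first to a horizontal segment from a far away point $x$ to $0$. With non-negligible probability, an open circuit in the $W$-neighbourhood of the segment surrounds the interior of $B_{3a}$. It meets $\{0\}\times[0,W]$. So $B_a(y)\lr\partial B_{2a}(y)$ is non-negligible for some $y\in a\Z^2$ with $\|y\|\le W$. If $x$ is far enough, the seed is disjoint from $B_{L'}(y)$, and on this box the measure is dominated by the wired one.
\end{proof}

\subsection{Removing the seed}

Set $x_1=(-3W,0)$, $x_2=(3W,0)$ and $K_i=B_{3a}(x_i)$. Let $D_1$ and $D_2$ be the $W$-neighbourhoods of the upper and lower halves of $\partial B_{3W}$. They are simply connected and their union $D$ is a ring. Their intersection consists of the two disjoint boxes $N_i=B_W(x_i)$. Let $T_i$ be the set of edges of $D_i$ that are not in $N_1\cup N_2$. Finally let $\Lambda=B_{8W}(x_1)$, which contains $D$ in its interior.

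\begin{lemma}\label{lem:ring}
For all edge parameters and every event $E$ depending only on the edges of $K_1$,
\[
\phi^0_D[E]+\phi_D^0[T_1\lr T_2]\ \ge\ \phi^{K_1}_{D_1}[\calS(K_2)]\cdot\phi^{K_2}_{D_2}[\calS(K_1)]\cdot\phi^1_\Lambda[E].
\]
\end{lemma}

The idea is that each half of the ring repays the cost of one seed, and that by the FKG inequality the two gains add up.

\begin{proof}
By continuity, assume that all parameters lie in $(0,1)$. Write $\phi=\phi^0_D$. Let $O_i$ be the event that all edges of $K_i$ are open, and $O=O_1\cap O_2$. Let $C_i$ be the event that all edges of $T_i$ are closed.

\paragraph{Step 1: Adding the two gains.} The FKG inequality for $\phi[\,\cdot\mid O]$ gives $\phi[O]\,\phi[O\cap C_1\cap C_2]\ge\phi[O\cap C_1]\,\phi[O\cap C_2]$. This can be rewritten as
\[
\phi[O]\;\phi^0_{N_1}[O_1]\,\phi^0_{N_2}[O_2]\ \ge\ \frac{\phi[C_1]\,\phi[C_2]}{\phi[C_1\cap C_2]}\;\phi^0_{D_1}[O]\,\phi^0_{D_2}[O].
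\]
Condition on the clusters of the endpoints of the edges of $T_1$. If they do not touch $T_2$, the conditional probability of $C_2$ is at least $\phi[C_2\mid C_1]$. The fraction above is therefore at least $\phi[T_1\nlr T_2]$. Moreover $\phi^0_{D_1}[O]\ge\phi^0_{N_1}[O_1]\,\phi^{K_1}_{D_1}[O_2]$ by monotonicity, and likewise with the indices exchanged. The factors $\phi^0_{N_i}[O_i]$ cancel, and we get
\begin{equation}\label{eq:ring1}
\phi[O]\ge\phi[T_1\nlr T_2]\;\phi^{K_1}_{D_1}[O_2]\;\phi^{K_2}_{D_2}[O_1].
\end{equation}

\paragraph{Step 2: Comparing with the wired measure.} Under $\phi^{K_1}_{D_1}$, reveal the dual cluster of infinity. On $\calS(K_2)$, the box $K_2$ lies in an unexplored part of $D_1$ bounded by an open circuit. The conditional law there dominates $\phi^1_\Lambda[\,\cdot\mid O_1]$. Let $\sigma_1=\phi^{K_1}_{D_1}[\calS(K_2)]$ and $\sigma_2=\phi^{K_2}_{D_2}[\calS(K_1)]$. Arguing in the same way in $D_2$, we find
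\[
\phi^{K_1}_{D_1}[O_2]\ge\sigma_1\,\phi^1_\Lambda[O_2\mid O_1],\qquad\phi^{K_2}_{D_2}[O_1]\ge\sigma_2\,\phi^1_\Lambda[O_1\mid O_2]\ge\sigma_2\,\phi^1_\Lambda[O_1].
\]
Together with \eqref{eq:ring1}, this gives
\begin{equation}\label{eq:ring2}
\phi[O]\ge\phi[T_1\nlr T_2]\,\sigma_1\sigma_2\,\phi^1_\Lambda[O].
\end{equation}

\paragraph{Step 3: From $O$ to $E$.} The measure $\phi$ is $\phi^1_\Lambda$ conditioned on all edges outside $D$ being closed, which is a decreasing event. So on configurations of $K_1\cup K_2$, the density of $\phi$ with respect to $\phi^1_\Lambda$ is decreasing, and it is smallest on $O$. Hence \eqref{eq:ring2} holds with $E$ in place of $O$. The lemma follows because $\sigma_1\sigma_2\phi^1_\Lambda[E]\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seeds}]
Apply Lemma \ref{lem:ring} to $E=\{B_a(x_1)\lr\partial B_{2a}(x_1)\}$. The three factors on the right-hand side are increasing in $\mathfrak p$, and their expectations are non-negligible by Lemma \ref{lem:move}. By the Harris inequality, one of $\bphi{}^0_D[E]$ and $\bphi{}^0_D[T_1\lr T_2]$ is non-negligible. In both cases $\bphi{}^0_D[B_a(y)\lr\partial B_{2a}(y)]$ is non-negligible for some $y\in a\Z^2$. After translating and enlarging the domain, we conclude by Lemma \ref{lem:glue} with $K=\emptyset$, $z=0$ and $d=a$.
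\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

From now on $1<q\le4$.

\subsection{If seeds do not spread, the model is subcritical}

We start with the usual finite-size criterion.

\begin{lemma}\label{lem:crit}
There is an absolute constant $\varepsilon_0>0$ such that $\nu$ is subcritical if and only if $\bphi{}^1_{\Lambda_{3m}}[\Lambda_m\lr\partial\Lambda_{3m}]<\varepsilon_0$ for some $m\ge1$.
\end{lemma}

\begin{proof}
Exponential decay implies the criterion by a union bound. Conversely, an open path from $0$ to $\partial\Lambda_N$ yields a self-avoiding path from $0$ in $m\Z^2$ with $\ell=\lfloor N/m\rfloor-4$ sites $x$, each satisfying $\Lambda_{3m}(x)\subset\Lambda_N$ and $\Lambda_m(x)\lr\partial\Lambda_{3m}(x)$. At least $\ell/169$ of the boxes $\Lambda_{3m}(x)$ are pairwise disjoint. By \eqref{eq:product}, the averaged probability is at most $4^\ell\varepsilon_0^{\ell/169}$.
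\end{proof}

\begin{proposition}\label{prop:nospread}
In the setting of Section \ref{sec:seeds}, if none of the laws $\nu_k$ is subcritical, then seeds spread.
\end{proposition}

\begin{proof}
Assume that seeds do not spread.

\paragraph{Step 1: Wired arcs have no long arms.} Let $D,I,F$ be as in Proposition \ref{prop:halve}, depending on $k$. Suppose that, in units of $n$, the diameter of $D$ is at most $L$ and the distance from $I$ to $F$ is at least $a$, for some fixed $0<a<L$. We claim that
\begin{equation}\label{eq:noarm}
\bphi{}^I_D[I\lr F]\text{ is negligible.}
\end{equation}
Choose $\rho<a$ such that $\bphi{}^{B_\rho}_{B_L}[B_\rho\lr\partial B_a]$ is negligible. A bounded number of successive halvings cuts $I$ into arcs $I'$ of length at most $\rho$. By Proposition \ref{prop:halve}, $\bphi{}^I_D[I\lr F]$ is at most a constant times the sum of the $\bphi{}^{I'}_D[I'\lr F]$. Each term is at most $\bphi{}^{B_\rho}_{B_L}[B_\rho\lr\partial B_a]$ by monotonicity, which proves the claim.

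\paragraph{Step 2: Dual seeds spread.} Take $D=B_1$, let $I$ consist of its left, top and right sides, and let $F=\{0\}\times[-1,0]$. If $I\nlr F$, a dual path entering through the bottom side goes around $F$, and so reaches the upper half of $D$. By \eqref{eq:noarm} the probability of this tends to $1$.

The dual of $\phi^I_D$ is the measure $\phi^{I^\star}_{D^\star}$ of the dual model, where $D^\star$ is the rectangle formed by the faces of $D$ and the row $I^\star$ of faces just below it. Thus \eqref{eq:noarm} fails for the dual model, with the upper half of $D^\star$ as target. By Step 1 applied to the dual laws, seeds spread for the dual model. Proposition \ref{prop:seeds} then gives $c>0$ and $0<d<r$ such that
\[
\lim\bphi{}^1_{B_r}[B_d\nlr\partial B_r]\ge c .
\]

\paragraph{Step 3: One hole destroys the wired boundary.} Fix a large integer $\ell$ and set $L=3r\ell$. For $1\le i\le\ell$ let $x_i=(3ri,2L)\in\partial B_{2L}$ and $H_i=\{B_d(x_i)\nlr\partial B_r(x_i)\}$. By \eqref{eq:product}, the limiting $\bphi{}^1_{B_{3L}}$-probability that no $H_i$ occurs is at most $(1-c)^\ell$.

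On $H_i$, condition on the clusters meeting $B_d(x_i)$. A path from $B_L$ to $\partial B_{3L}$ must avoid them. Off these clusters, the conditional law is dominated by the measure in which all edges touching $B_d(x_i)$ are closed. On $B_{2L}$ that measure is dominated by $\phi^{I_i}_{B_{2L}}$, where $I_i=\partial B_{2L}\setminus B_d(x_i)$. Therefore
\[
\phi^1_{B_{3L}}\big[H_i\cap\{B_L\lr\partial B_{3L}\}\big]\le\phi^{I_i}_{B_{2L}}[I_i\lr F_i],
\]
where $F_i$ is the union of $B_L$ and the vertical segment joining it to $x_i$. By \eqref{eq:noarm}, the expectation of the right-hand side is negligible. Summing over $i$ gives
\[
\lim\bphi{}^1_{B_{3L}}[B_L\lr\partial B_{3L}]\le(1-c)^\ell .
\]
For large $\ell$ this is smaller than $\varepsilon_0$. By Lemma \ref{lem:crit} some $\nu_k$ is subcritical, a contradiction.
\end{proof}

\subsection{Completing the proofs}

We use the following consequence of the FKG inequality, in lattice units. There is an absolute constant $C$ such that for integers $1\le d\le r\le N/4$,
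\begin{equation}\label{eq:chain}
\bphi{}^0_{A_N}[\scrC(A_N)]\ge\bphi{}^0_{\Lambda_r}[\calS(\Lambda_d)]^{CN/d}.
\end{equation}
Indeed, cover $\partial\Lambda_{\lfloor3N/2\rfloor}$ by the interiors of at most $CN/d$ boxes $\Lambda_d(x)$ centred on it. If none of them is dual-connected to the outside of the corresponding $\Lambda_r(x)$, then no dual path crosses $A_N$.

\begin{proof}[Proof of Theorem \ref{thm:tri}]
Write $u_N=\bphi{}^0_{A_N}[\scrC(A_N)]$. We first show that $u_N$ is bounded from below, uniformly over $N$ and over all laws that are not subcritical. Suppose instead that $u_{N_k}\to0$ for such laws $\nu_k$.

By Lemma \ref{lem:crit} with $m=1$, the mean $\E[\mathbf p_e]$ is bounded from below. The averaged measure dominates Bernoulli percolation of parameter $\E[\mathbf p_e]/q$, so $N_k\to\infty$. Choose powers of two $n_k\to\infty$ such that $N_k/n_k\to\infty$ and $N_k/n_k=o(\log(1/u_{N_k}))$. By Propositions \ref{prop:nospread} and \ref{prop:seeds}, there are $a,L,c>0$ such that $\bphi{}^0_{B_L}[\calS(B_a)]\ge c$ for infinitely many $k$. For these $k$, \eqref{eq:chain} gives $\log(1/u_{N_k})=O(N_k/n_k)$, a contradiction.

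If $\nu$ is not supercritical, the same result applies to the dual law, in the annuli of the dual lattice. The covering argument for \eqref{eq:chain} transfers it to a lower bound on $\bphi{}^1_{A_N}[\scrC^\star(A_N)]$ for large $N$. Bounded $N$ is again handled by comparison with Bernoulli percolation. So a law that is neither subcritical nor supercritical satisfies $\mathrm{RSW}(c)$ with $c=c(q)$.

The three properties exclude each other. Exponential decay for one of the two models contradicts $\mathrm{RSW}(c)$. It cannot hold for both, because every square has a primal or a dual crossing. Finally, a self-dual law is subcritical if and only if it is supercritical, so it is neither.
\end{proof}

By \eqref{eq:product},
\begin{equation}\label{eq:onearm}
\phi^1_{\Lambda_n}[0\lr\partial\Lambda_n]\le\prod_{j\ge0:\ 2\cdot4^j\le n}\Big(1-\phi^1_{A_{4^j}}[\scrC^\star(A_{4^j})]\Big).
\end{equation}
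The factors are independent. So under $\mathrm{RSW}(c)$ the expectation is at most $n^{-c'}$ for all $n\ge2$, where $c'>0$ depends only on $c$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the model is supercritical, then $\theta>0$ by the Peierls argument. In the other two cases of Theorem \ref{thm:tri} we have $\theta=0$, using \eqref{eq:onearm}. The supercritical values of $\beta$ are therefore exactly those with $\theta(\beta)>0$.

The probability in Lemma \ref{lem:crit} is continuous in $\beta$. Hence the subcritical and the supercritical values of $\beta$ form two disjoint open sets. Since $\theta$ is non-decreasing, the second set is $(\beta_c,\infty)$. So $\beta_c$ belongs to neither, and Theorem \ref{thm:tri} gives $\mathrm{RSW}(c)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The upper bound of the second item, and with it $\theta(\beta_c)=0$, follows from \eqref{eq:onearm}. The third item follows, with a smaller exponent, from Markov's inequality, the Borel--Cantelli lemma along powers of $2$, and monotonicity in $n$.

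In particular, almost surely, the $\phi^1_{\Lambda_n}$-probability that a fixed box is connected to $\partial\Lambda_n$ tends to $0$. Off the cluster of $\partial\Lambda_n$, the conditional law is dominated by $\phi^0_{\Lambda_n}$. Hence the wired and free limits coincide.

For the lower bound, the covering argument for \eqref{eq:chain} shows that every axis-parallel $m\times8m$ rectangle is crossed lengthwise with $\bphi$-probability at least $c(q)$. Crossings of $O(\log n)$ such rectangles, together with a bounded number of open edges, connect $0$ to $x$. We conclude by the FKG inequality.
\end{proof}

\appendix

\section{Proof of the geometric lemma}\label{app}

We first treat continuous curves.

\begin{lemma}\label{lem:curve}
Every non-constant continuous curve in the plane has a subarc whose bounding box, taken parallel either to the axes or to the diagonals, has two different side lengths.
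\end{lemma}

\begin{proof}
Suppose that the two coordinates have the same oscillation on every time interval. Fix a small $w>0$ and take a minimal interval on which this common oscillation equals $w$. By minimality, each coordinate attains its maximum and minimum only at the endpoints of the interval. The subarc thus joins two opposite corners of its bounding square and avoids the other two. Its extent along one diagonal is $\sqrt2\,w$, and along the other it is strictly smaller.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:geo}]
Rescale the lattice by $1/n$ and write $r_j=2^{-j}$. Discard from $\calJ$ the finitely many $j$ for which $12r_j$ exceeds $d$ or the distance from $U'$ to $\partial U$. Enumerate the long rectangles in $U$ with dyadic corners and diameter at most $d/10$.

Suppose that the lemma fails. Then for every $i$ there is a configuration $\omega_i$, on an arbitrarily fine lattice, that contains a path $P_i\subset U'$ with endpoints at distance at least $d$, satisfies the cell bounds for all $j\le i$, and crosses none of the first $i$ rectangles.

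\paragraph{Step 1: Constructing equicontinuous paths.} A \emph{link of level $j$} is a pair of vertices in a common $r_j$-cell. Let $P$ be an open path in the cluster of $P_i$, at distance more than $r_j$ from the complement of $U$, with $j\in\calJ$ and $j\le i$. Every edge of $P$ lies in an $r_j$-cell at a point of $U$. Taking a shortest chain of such cells, we can join the endpoints of $P$ by at most $a_j$ consecutive links of level $j$, whose cells all meet $P$. We add trivial links so that there are exactly $a_j$.

Apply this to $P_i$ with the first element of $\calJ$. Join the two vertices of each resulting link by a path in its cell, and apply the same procedure to this path with the next element of $\calJ$. Continue up to the last element of $\calJ$ not exceeding $i$. An $r_j$-cell has diameter at most $4r_j$, so everything that descends from a link of level $j$ stays within distance $8r_j$ of any point of its cell. In particular the construction stays far enough from $\partial U$.

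Joining the last links by paths in their cells gives an open path $\Gamma_i$ with the same endpoints as $P_i$. Parametrise it by $[0,1]$ so that all links of a given level take equal time. The number of links of level $j$ does not depend on $i$. The sequence $(\Gamma_i)$ is therefore equicontinuous.

\paragraph{Step 2: Passing to the limit.} A subsequence of $(\Gamma_i)$ converges uniformly to a non-constant curve in $U$. Apply Lemma \ref{lem:curve} to a sufficiently small non-constant piece of this curve. Make the resulting bounding box slightly shorter and slightly wider. We obtain a rectangle from our enumeration that is crossed by every uniformly close curve, and thus by $\Gamma_i$ for infinitely many $i$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M. Aizenman and A. Burchard. Hölder regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999).
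\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990).
\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant. Log-concave polynomials III: Mason's ultra-log-concavity conjecture for independent sets of matroids. arXiv:1811.01600.
\bibitem{AM} E. Avérous and R. Mahfouf. The near-critical random bond FK-percolation model. arXiv:2509.08938.
\bibitem{BK} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).
\bibitem{BH} P. Brändén and J. Huh. Lorentzian polynomials. \emph{Ann. of Math.} 192 (2020).
\bibitem{CJ} J. Cardy and J. L. Jacobsen. Critical behavior of random-bond Potts models. \emph{Phys. Rev. Lett.} 79 (1997).
\bibitem{CS} L. Chayes and K. Shtengel. Critical behavior for 2D uniform and disordered ferromagnets at self-dual points. \emph{Comm. Math. Phys.} 204 (1999).
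\bibitem{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. Éc. Norm. Supér.} 54 (2021).
\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349 (2017).
\bibitem{DT} H. Duminil-Copin and V. Tassion. Renormalization of crossing probabilities in the planar random-cluster model. arXiv:1901.08294.
\bibitem{Gla} N. Gladkov. Percolation inequalities and decision trees. arXiv:2408.08457.
\bibitem{GZ} N. Gladkov and A. Zimin. Bond percolation does not simulate site percolation. Preprint (2024).
\bibitem{GL} A. Glazman and P. Lammers. Delocalisation and continuity in 2D: loop O(2), six-vertex, and random-cluster models. \emph{Comm. Math. Phys.} 406 (2025).
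\bibitem{Gri} G. Grimmett. \emph{The Random-Cluster Model}. Springer (2006).
\bibitem{Har} A. B. Harris. Effect of random defects on the critical behaviour of Ising models. \emph{J. Phys. C} 7 (1974).
\bibitem{Lud} A. W. W. Ludwig. Critical behavior of the two-dimensional random $q$-state Potts model by expansion in $(q-2)$. \emph{Nuclear Phys. B} 285 (1987).
\bibitem{Mah} R. Mahfouf. The near critical random bond Ising model via embedding deformation. arXiv:2509.08928.
\bibitem{OA1} OpenAI. Quenched SLE universality for weakly disordered FK--Ising interfaces. Preprint (2026), github.com/openai/math.
\bibitem{OA2} OpenAI. Quenched SLE$_3$ universality for the weak random-bond Ising model. Preprint (2026), github.com/openai/math.
\bibitem{Rei} D. Reimer. Proof of the van den Berg--Kesten conjecture. \emph{Combin. Probab. Comput.} 9 (2000).
\bibitem{SS} Z.-Y. Su and X. Sun. The rounding length of the planar random-bond Potts model. arXiv:2612.07742.
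\end{thebibliography}

\end{document}
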